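# Comfort's question on powers of countably compact groups: the exact ZFC bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Comfort asked whether, for every cardinal $\alpha\le 2^{\mathfrak c}$, there is a topological group $G$ such that $G^\gamma$ is countably compact for all $\gamma<\alpha$ but $G^\alpha$ is not. We construct such groups in ZFC, without non-trivial convergent sequences, for all $2\le\alpha\le\max(\mathfrak h,\mathfrak t^+)$. In particular this covers $\alpha=\aleph_2$. In the Miller model there is no such group for any $\alpha>\aleph_2$. So Comfort's question is independent of ZFC, and $\aleph_2$ is the exact ZFC bound on the aleph scale. The same method shows in ZFC that neither selective pseudocompactness nor countable pracompactness is productive for topological groups.

## 1. Introduction

Topological groups are Hausdorff. Call a cardinal $\alpha\ge1$ *realizable* if there is a topological group $G$ such that $G^\gamma$ is countably compact for every cardinal $\gamma<\alpha$ and $G^\alpha$ is not countably compact. Trivially $1$ is realizable. Ginsburg and Saks [9] proved that no $\alpha>2^{\mathfrak c}$ is realizable. Question 477 of *Open Problems in Topology*, due to Comfort [5], asks whether every $\alpha\le2^{\mathfrak c}$ is realizable.

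### Previous results

Hart and van Mill [10] realized $2$ under $\mathrm{MA}_{\rm countable}$. Tomita [15] realized every $\alpha\le 2^{\mathfrak c}$, assuming that there are $2^{\mathfrak c}$ selective ultrafilters and that $2^{<2^{\mathfrak c}}=2^{\mathfrak c}$.

In ZFC, Hrušák, van Mill, Ramos-García and Shelah [11] constructed an infinite countably compact Boolean group without non-trivial convergent sequences. Rodrigues, Szeptycki and Tomita [13] recently constructed one whose $\omega$-th power is countably compact. Combined with a transfer theorem of Tomita [16], this realizes every $\alpha\le\aleph_1$. To my knowledge, no larger cardinal was known to be realizable in ZFC.

A space is *selectively pseudocompact* if, for every sequence of non-empty open sets $U_n$, there are points $x_n\in U_n$ such that $(x_n)$ has a $p$-limit for some free ultrafilter $p$. It is *countably pracompact* if it has a dense subset all of whose infinite subsets accumulate in the space. Countable compactness implies countable pracompactness, which implies selective pseudocompactness.

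García-Ferreira and Tomita [7] asked whether selective pseudocompactness is productive for groups. Under CH they found groups with $G^m$ countably compact and $G^{m+1}$ not selectively pseudocompact [8]. Under MA there is a countably compact group whose square is not countably pracompact [2]. Both productivity problems are listed as open in ZFC in [18, Questions 1.7 and 1.8]. Question 1.10 of [18] is the analogue of Comfort's question for selective pseudocompactness. Its case $\alpha=\omega$ had no consistent answer.

### New results

As usual, $\mathfrak t$ is the tower number and $\mathfrak h$ is the distributivity number.

**Theorem A (ZFC).** For every cardinal $\alpha$ with $2\le\alpha\le\max(\mathfrak h,\mathfrak t^+)$, there is a Boolean topological group $G$ without non-trivial convergent sequences such that $G^\gamma$ is countably compact for all $\gamma<\alpha$ and $G^\alpha$ is not. In particular, every $\alpha\le\aleph_2$ is realizable.

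**Theorem B.** Under near coherence of filters (NCF), no $\alpha>\mathfrak c$ is realizable.

NCF and $\mathfrak c=\aleph_2$ hold in the Miller model [4], whereas GCH implies $2^{\mathfrak c}=\mathfrak t^+$. This gives the following.

**Corollary.** Comfort's Question 477 is independent of ZFC. ZFC proves that all cardinals $1\le\alpha\le\aleph_2$ are realizable, and it is consistent that no others are.

Theorem B is a short variant of the Ginsburg–Saks argument and may well be folklore for spaces (compare [19]). Its role is to show that Theorem A is sharp.

**Theorem C (ZFC).**

1. For every integer $m\ge1$ there is a Boolean topological group $G$ without non-trivial convergent sequences such that $G^m$ is countably compact and $G^{m+1}$ is not selectively pseudocompact.
2. If all finite powers of a topological group are selectively pseudocompact, then all its powers are.

This settles both productivity problems in ZFC. It also answers [18, Question 1.10] completely: the cardinals that occur there are exactly the positive integers.

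### Method

We start from the idea of Shakhmatov and Yañez [14]. One adjoins ultrafilter limits as new generators, uses the characters that are *coherent* with these limits, and shows that such characters destroy every convergent sequence. In [14], the sequences that receive limits are disjoint columns of a basis. Section 2 gives a condition under which every countable piece of a long iteration has that form.

The iteration is a partial version of the iterated ultrapowers of [11], and Section 3 adapts the block ultrafilters of [11] and [17]. The main new step is Section 4. It treats $\mathfrak t$ sequences at once by running their leading terms along unused branches of a base matrix.

### Conventions and quoted facts

Boolean groups are vector spaces over $\mathbb F_2$, and a *character* is a linear functional. Independence means linear independence of an indexed family. "$p$-a.e." means "on a set in $p$", and $\subseteq^*$ is inclusion modulo a finite set. A filter is *free* if it contains all cofinite sets.

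A power $X^\gamma$ is countably compact if and only if any $\gamma$ sequences in $X$ have $p$-limits for one common free ultrafilter $p$ on $\omega$.

We use the following facts.

* **(F1)** [3, §6] We have $\aleph_1\le\mathfrak t\le\mathfrak h\le\mathfrak c$. The cardinal $\mathfrak t$ is regular, and $2^{<\mathfrak t}=\mathfrak c$. Every $\subseteq^*$-decreasing sequence in $[\omega]^\omega$ of length less than $\mathfrak t$ has an infinite pseudo-intersection. Fewer than $\mathfrak h$ dense open subsets of $([\omega]^\omega,\subseteq^*)$ have a common element.
* **(F2)** (Base matrix theorem [1].) There are $\mathfrak h$ maximal almost disjoint families on $\omega$ such that every infinite subset of $\omega$ almost contains a member of one of them.
* **(F3)** (Kunen [12].) There are $2^{\mathfrak c}$ weak P-points in $\omega^*$. Countably many distinct weak P-points form a discrete set, so one can choose pairwise disjoint sets, one from each.

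## 2. Limit chains and coherent splitting

A *limit chain* of length $\lambda$ is an increasing continuous chain $(H_\xi)_{\xi\le\lambda}$ of Boolean groups, built as follows. At stage $\xi<\lambda$ we are given a subspace $T_\xi\subseteq H_\xi^\omega$, called the *task*, and we choose a free ultrafilter $p_\xi$ on $\omega$. The task may depend on the earlier stages.

Let $S_\xi$ be the span of $T_\xi$ and the constant sequences in $H_\xi$. Let $H_{\xi+1}$ be $S_\xi$ modulo equality $p_\xi$-a.e., with $H_\xi$ identified with the classes of the constants. Write $L_\xi:S_\xi\to H_{\xi+1}$ for the quotient map. Thus

$$L_\xi(s)\in H_\xi\iff s\text{ is constant }p_\xi\text{-a.e.},\tag{1}$$

and in that case $L_\xi(s)$ is the constant value.

Put $H=H_\lambda$. A character $\varphi$ of $H$ is *coherent* if

$$\varphi(L_\xi(s))=p_\xi\text{-}\lim_n\varphi(s(n))\qquad(\xi<\lambda,\ s\in S_\xi).$$

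Read as a recursive definition, this formula shows that **every character of $H_0$ has a unique coherent extension**. Give $H$ the weak topology of the coherent characters. Then $L_\xi(s)$ is a $p_\xi$-limit of $s$. We need a condition that makes this topology Hausdorff and excludes convergent sequences.

Consider a countable family of pairs $(v_c,p_c)$, where each $v_c$ is a sequence in a vector space $V$ and each $p_c$ is a free ultrafilter. Call it *essentially independent* if there are $U_c\in p_c$ such that $(v_c(n))_{c,\ n\in U_c}$ is independent.

**Lemma 2.1.** Let $I$ be countable, let $(v_c(n))_{c\in I,\,n\in U_c}$ be independent in $V$, and let $a_c\in V$ for $c\in I$. After deleting finitely many points from each $U_c$, the family $(v_c(n)+a_c)$ is independent.

*Proof.* Assume $I\subseteq\omega$, and extend the given family to a basis of $V$. Delete from $U_c$ those $n$ for which $v_c(n)$ lies in the support of some $a_d$ with $d\le c$. In a non-empty finite sum of the remaining translated vectors, take a term $v_c(n)+a_c$ with $c$ largest. The basis vector $v_c(n)$ occurs exactly once in the sum, so the sum is non-zero. ∎

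**Definition.** A limit chain is *free* if the following holds. For every countable $J\subseteq\lambda$ and all countable subspaces $Z_\xi\subseteq H_{\xi+1}/H_\xi$ $(\xi\in J)$, there are $s_{\xi,j}\in S_\xi$ $(j<\dim Z_\xi)$ such that:

* for each $\xi$, the cosets $L_\xi(s_{\xi,j})+H_\xi$ form a basis of $Z_\xi$;
* the whole family $(s_{\xi,j},p_\xi)_{\xi,j}$ is essentially independent.

**Lemma 2.2.** Suppose the chain is free and $X\subseteq H$ is countable. Then there are a countable subgroup $C\supseteq X$, a countable set $J\subseteq\lambda$, cardinals $d_\xi\le\min(\omega,\dim(H_{\xi+1}/H_\xi))$, and sequences $b_{\xi,j}$ in $C$ $(\xi\in J,\ j<d_\xi)$ such that:

1. $(b_{\xi,j},p_\xi)_{\xi,j}$ is essentially independent;
2. if a character $\varphi$ of $C$ satisfies $\varphi\circ b_{\xi,j}=0$ $p_\xi$-a.e. for all $\xi,j$, then $\varphi$ extends to a coherent character of $H$.

*Proof.* For each $\xi$ and each $x\in H_{\xi+1}\setminus H_\xi$, fix $s_x\in S_\xi$ with $L_\xi(s_x)=x$. Choose a countable subgroup $C\supseteq X$ that contains the range of $s_x$ for every $x\in C\setminus H_0$. Let $Z_\xi$ be the image of $C\cap H_{\xi+1}$ in $H_{\xi+1}/H_\xi$. Put $d_\xi=\dim Z_\xi$ and $J=\{\xi:Z_\xi\ne0\}$. The set $J$ is countable.

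Take $s_{\xi,j}$ as in the definition of freeness. Choose $z_{\xi,j}\in C\cap(L_\xi(s_{\xi,j})+H_\xi)$, and put

$$b_{\xi,j}(n)=s_{z_{\xi,j}}(n)+z_{\xi,j}.$$

By (1), the sequences $b_{\xi,j}$ and $s_{\xi,j}$ differ by a constant $p_\xi$-a.e. Lemma 2.1 now gives assertion 1.

Let $\varphi$ be as in assertion 2. Extend its restriction to $C\cap H_0$ first to $H_0$, and then to a coherent character $\psi$. We show by induction that $\psi=\varphi$ on $C\cap H_\xi$. Limit steps are clear. The space $C\cap H_{\xi+1}$ is spanned by $C\cap H_\xi$ and the elements $z=z_{\xi,j}$. Since $s_z$ takes values in $C\cap H_\xi$,

$$\psi(z)=p_\xi\text{-}\lim_n\psi(s_z(n))=p_\xi\text{-}\lim_n\varphi(s_z(n))=\varphi(z).$$

This completes the induction. ∎

The next proposition is the coherent splitting principle of [14] in our setting.

**Proposition 2.3.** If the chain is free, then $H$ is Hausdorff and has no non-trivial convergent sequences.

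*Proof.* Given a countable $X\subseteq H$, apply Lemma 2.2. Choose sets $U_{\xi,j}\in p_\xi$ witnessing essential independence, and extend the vectors $b_{\xi,j}(n)$, $n\in U_{\xi,j}$, to a basis $B$ of $C$. Each $b_{\xi,j}$ carries $p_\xi$ to a free ultrafilter $u_{\xi,j}$ on $B$.

For $E\subseteq B$, let $\chi_E$ be the character that equals $1$ on $E$ and $0$ on $B\setminus E$. If $E$ belongs to no $u_{\xi,j}$, then $\chi_E$ extends to a coherent character. This applies to singletons, so $H$ is Hausdorff.

Suppose non-zero elements $x_n$ converge to $0$, and take $X=\{x_n:n\in\omega\}$. Using singletons, we see that each member of $B$ lies in the support of only finitely many $x_n$. Passing to a subsequence, assume the supports are pairwise disjoint, and pick $y_n$ in the support of $x_n$.

Take an uncountable almost disjoint family of infinite subsets of $\{y_n:n\in\omega\}$. Each $u_{\xi,j}$ contains at most one of its members, so some member $E$ belongs to no $u_{\xi,j}$. Then $\chi_E(x_n)=1$ for infinitely many $n$, a contradiction. ∎

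## 3. Tasks of dimension less than $\mathfrak h$

Consider the following property of a family $(r_\xi)$ of free ultrafilters.

> $(*)$ Let $V$ be a vector space over $\mathbb F_2$ and let $J$ be a countable set of indices. Suppose that, for each $\xi\in J$, the family $(v_{\xi,j},r_\xi)_{j<d_\xi}$ is essentially independent in $V$, where $d_\xi\le\omega$. Then the union of these families is essentially independent.

Property $(*)$ is preserved if each $r_\xi$ is replaced by its image under an injection $a_\xi:\omega\to\omega$. To see this, apply it to the sequences $v_{\xi,j}\circ a_\xi$.

The next lemma uses the block construction of [11]. See [17] for an extension of that construction to $2^{\mathfrak c}$ ultrafilters.

**Lemma 3.1.** There is a family $(r_\xi)_{\xi<2^{\mathfrak c}}$ satisfying $(*)$.

*Proof.* Partition $\omega$ into consecutive finite intervals $I_k$ with $|I_k|>kM_k$, where $M_k=1+\sum_{n<\min I_k}(n+1)$. Then

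$$\mathcal D=\{U\subseteq\omega:\ \sup_k|I_k\setminus U|/M_k<\infty\}$$

is a free filter, and each of its members meets all but finitely many $I_k$. Take distinct weak P-points $w_\xi$ $(\xi<2^{\mathfrak c})$. Let $r_\xi$ be an ultrafilter containing $\mathcal D$ and all sets $\bigcup_{k\in K}I_k$ with $K\in w_\xi$.

Let $U_{\xi,j}\in r_\xi$ witness the hypothesis of $(*)$. We may assume $\min U_{\xi,j}\ge j$. By (F3), choose pairwise disjoint sets $K_\xi\in w_\xi$ for $\xi\in J$.

Go through the numbers $k\in\bigcup_{\xi\in J}K_\xi$ in increasing order, keeping an independent family of vectors. If $k\in K_\xi$, consider the finite independent family

$$(v_{\xi,j}(n):\ j<d_\xi,\ n\in I_k\cap U_{\xi,j}).$$

Fewer than $M_k$ vectors have been kept so far, because each $n<\min I_k$ has contributed at most $n+1$. By the exchange lemma, we can discard at most $M_k$ members of the new family and keep the rest, preserving independence.

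For fixed $\xi,j$, the set of $n$ for which $v_{\xi,j}(n)$ is discarded has its complement in $\mathcal D$. So the set of $n$ for which it is kept belongs to $r_\xi$. ∎

**Lemma 3.2.** Let $T\subseteq V^\omega$ be a subspace of dimension less than $\mathfrak h$. There is an infinite $A\subseteq\omega$ with the following property. Suppose $p$ is a free ultrafilter containing $A$, and $(s_j)_{j<d}$, with $d\le\omega$, is a family in $T$ no non-empty finite subsum of which is constant $p$-a.e. Then $(s_j,p)_{j<d}$ is essentially independent.

*Proof.* Fix a finite tuple $(s_j)_{j<k}$ in $T$. Consider the infinite sets $A$ that have a cofinite subset $A'$ such that either some non-empty subsum is constant on $A'$, or $(s_j(n))_{j<k,\,n\in A'}$ is independent. This family of sets is open.

It is also dense. Suppose no non-empty subsum is constant on an infinite subset of a given infinite set. Then every such subsum is finite-to-one on that set. We can therefore choose $n_0<n_1<\cdots$ in it so that each non-empty subsum, evaluated at $n_l$, lies outside the span of $\{s_j(n_i):j<k,\ i<l\}$.

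There are fewer than $\mathfrak h$ tuples, so some $A$ lies in all these families.

Given $p$ and $(s_j)_{j<d}$, we recursively choose cofinite sets $U_j\subseteq A$ so that $(s_i(n))_{i\le j,\,n\in U_i}$ is independent. At step $j$, take a cofinite $A'\subseteq A$ such that $(s_i(n))_{i\le j,\,n\in A'}$ is independent. Only finitely many of the previously chosen vectors $s_i(n)$ have $n\notin A'$. So deleting finitely many points from $A'$ gives a suitable $U_j$. ∎

**Proposition 3.3.** Let $\lambda=2^{\mathfrak c}$. If every task has dimension less than $\mathfrak h$, then the $p_\xi$ can be chosen, each at its own stage, so that the chain is free and $(p_\xi)_{\xi<\lambda}$ satisfies $(*)$.

*Proof.* Take $(r_\xi)$ from Lemma 3.1. At stage $\xi$, apply Lemma 3.2 to $T_\xi$, and let $p_\xi$ be the image of $r_\xi$ under the increasing enumeration of $A$. Then $(p_\xi)$ satisfies $(*)$.

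To check freeness, choose sequences in $T_\xi$ representing any basis of $Z_\xi$. By (1) and Lemma 3.2, they are essentially independent for each fixed $\xi$. Now apply $(*)$. ∎

## 4. Tasks of dimension $\mathfrak t$

If $\mathfrak t<\mathfrak h$, Section 3 already covers these tasks. **In this section assume $\mathfrak t=\mathfrak h$**, and put

$$\kappa=\mathfrak t,\qquad\lambda=2^\kappa,\qquad\Lambda=\lambda^+,\qquad W=[\Lambda]^{<\omega}.$$

Addition in $W$ is symmetric difference.

### Branches and tower filters

Take a maximal almost disjoint family of countably infinite subsets of $\Lambda$. Apply (F2) inside each member, and take unions level by level. This gives almost disjoint families $\mathcal A_\eta\subseteq[\Lambda]^\omega$ $(\eta<\kappa)$ such that every infinite subset of $\Lambda$:

* has infinite intersection with some member of $\mathcal A_\eta$, for each $\eta$;
* almost contains a member of $\mathcal A=\bigcup_\eta\mathcal A_\eta$.

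A *branch* is an element of $\prod_{\eta<\kappa}\mathcal A_\eta$ any two of whose terms have infinite intersection. A free filter on $\Lambda$ *follows* a branch if it contains all its terms. In that case, every member of $\mathcal A$ that lies in the filter is a term of the branch. Free filters following different branches are *incompatible*, meaning that they contain disjoint sets.

A *tower filter* is a filter on $\omega$ generated by the cofinite sets and a $\subseteq^*$-decreasing $\kappa$-sequence of infinite sets. Since $\kappa$ is regular and uncountable, a tower filter is a *P-filter*: any countably many of its members have a pseudo-intersection in it. Its image under a map that is injective on one of its members is again a free P-filter.

**Lemma 4.1.** Given countably many pairwise incompatible free P-filters $\mathcal G_k$, there are pairwise disjoint sets $E_k\in\mathcal G_k$.

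*Proof.* For $l\ne k$, choose $E_{kl}\in\mathcal G_k$ whose complement is in $\mathcal G_l$. Choose $E'_k\in\mathcal G_k$ almost contained in every $E_{kl}$. The complement of $E'_k$ then lies in each $\mathcal G_l$ with $l\neq k$. Put $E_k=E'_k\setminus\bigcup_{l<k}E'_l$. ∎

### Leading functions

Let $s\in W^\omega$ and let $A\subseteq\omega$ be infinite. Say that $s$ is *still* on $A$ if it is constant on a cofinite subset of $A$. Say that $s$ is *moving* on $A$ if, for some $c\in W$, the function

$$\ell_s(n)=\max(s(n)+c)$$

is defined and strictly increasing on a cofinite subset of $A$. Extend $\ell_s$ arbitrarily where it is undefined.

If $s$ is moving on $A$, then for every finite $F\supseteq c$,

$$\ell_s(n)=\max(s(n)\setminus F)\quad\text{for all but finitely many }n\in A.\tag{2}$$

Indeed, $\ell_s(n)\notin F$ for all but finitely many $n\in A$. So, up to finitely many values on $A$, the *leading function* $\ell_s$ does not depend on $c$.

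For a tower filter $\mathcal F$, call $s$ still or moving *for $\mathcal F$* if it is so on some member of $\mathcal F$. In the moving case, $\ell_s$ is well defined modulo $\mathcal F$.

**Lemma 4.2.** Let $T\subseteq W^\omega$ be a subspace with $|T|\le\kappa$, and let $\mathcal B$ be a set of fewer than $2^\kappa$ branches. There is a tower filter $\mathcal F$ such that:

* **(a)** each $s\in T$ is still or moving for $\mathcal F$;
* **(b)** if $s,t\in T$ are moving, then either $\ell_s=\ell_t$ on a member of $\mathcal F$, or $\ell_s(\mathcal F)$ and $\ell_t(\mathcal F)$ are incompatible;
* **(c)** if $s\in T$ is moving, then $\ell_s(\mathcal F)$ follows a branch that is not in $\mathcal B$.

*Proof.* For $s,t\in T$ and $\eta<\kappa$, consider these requirements on an infinite set $A\subseteq\omega$.

1. $s$ is still or moving on $A$.
2. One of $s,t$ is still on $A$; or both are moving on $A$, and either their leading functions agree at all but finitely many points of $A$, or $\ell_s[A]\cap\ell_t[A]$ is finite.
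3. $s$ is still on $A$; or $s$ is moving on $A$ and $\ell_s[A]$ is almost contained in a member of $\mathcal A_\eta$.

Each requirement is inherited by infinite almost subsets. We check that each can be met inside any infinite set.

For requirement 1, we are done if $s$ vanishes infinitely often on the set. Otherwise pass to an infinite subset on which $\max s(n)$ is strictly increasing or constant. In the first case we are done. If it is constantly $\beta$, repeat the argument with $s+\{\beta\}$, whose values on this subset are subsets of $\beta$. The ordinals $\beta$ decrease, so the process stops.

For requirement 2, we may assume both sequences are moving. If their leading functions agree infinitely often, take the set where they agree. Otherwise use their injectivity to choose points recursively so that the two ranges are disjoint.

Requirement 3 follows from requirement 1 and the maximality of $\mathcal A_\eta$.

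Enumerate all these requirements in a sequence of length $\kappa$. By (F1), we can meet them one after another along a decreasing $\kappa$-sequence. The resulting filter satisfies (a) and (b), and for each moving $s$ the filter $\ell_s(\mathcal F)$ follows some branch. It remains to avoid $\mathcal B$.

*Case 1: $2^\kappa=\mathfrak c$.* For each $s\in T$, add one more requirement: $s$ is still on $A$, or $s$ is moving on $A$ and $\ell_s[A]\subseteq^*E$ for some $E\in\mathcal A$ that is not a term of any branch in $\mathcal B$.

This too can be met inside any infinite set. If $s$ is moving on $A$, then $\ell_s[A]$ has $\mathfrak c$ pairwise almost disjoint infinite subsets, and each of them almost contains a member of $\mathcal A$. A branch has at most one of these members as a term. Since $|\mathcal B|<\mathfrak c$, one of them, say $E$, lies on no branch in $\mathcal B$. Pass to $A\cap\ell_s^{-1}[E]$.

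A tower filter meeting all the requirements satisfies (c).

*Case 2: $2^\kappa>\mathfrak c$.* Write $T=\{s_\zeta:\zeta<\kappa\}$, allowing repetitions. We construct infinite sets $A_\sigma$, indexed by binary sequences $\sigma$ of length less than $\kappa$, that are $\subseteq^*$-decreasing along extensions. Start with $A_\emptyset=\omega$ and take pseudo-intersections at limit levels.

Let $\sigma$ have length $\eta$. Shrink $A_\sigma$ to an infinite set $A$ that meets the $\eta$-th requirement and on which $s_\eta$ is still or moving. By the earlier steps, every $s_\zeta$ with $\zeta\le\eta$ is now still or moving on $A$. We choose $A_{\sigma0},A_{\sigma1}\subseteq^*A$ with the following property.

> $(\dagger)$ If $\zeta\le\eta$ and $s_\zeta$ is moving on $A$, then there are almost disjoint $E_0,E_1\in\mathcal A$ with $\ell_{s_\zeta}[A_{\sigma i}]\subseteq^*E_i$ for $i=0,1$.

To do this, start with the pair $(A,A)$ and treat the relevant $\zeta$ in turn. Given the current pair $(A^0,A^1)$, choose disjoint infinite sets $Y_i\subseteq\ell_{s_\zeta}[A^i]$ and members $E_i\subseteq^*Y_i$ of $\mathcal A$. Replace $A^i$ by $A^i\cap\ell_{s_\zeta}^{-1}[E_i]$. Since $\eta<\mathfrak t$, we can take pseudo-intersections at limit steps.

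Each $f:\kappa\to2$ gives a tower filter $\mathcal F_f$, generated by the sets $A_{f\restriction\eta}$, that meets all the requirements.

Fix $\zeta<\kappa$, $\tau:\zeta\to2$ and $b\in\mathcal B$. There is at most one $f\supseteq\tau$ such that $s_\zeta$ is moving for $\mathcal F_f$ and $\ell_{s_\zeta}(\mathcal F_f)$ follows $b$. Indeed, two such functions would split at a node of length at least $\zeta$. The sequence $s_\zeta$ would be moving on the set $A$ used at that node, and the almost disjoint sets $E_0,E_1$ from $(\dagger)$ would both be terms of $b$.

Hence (c) fails for at most $\kappa\cdot2^{<\kappa}\cdot|\mathcal B|\le\max(\mathfrak c,|\mathcal B|)<2^\kappa$ functions $f$. Any other $f$ gives the required filter. ∎

**Proposition 4.3.** Assume $\mathfrak t=\mathfrak h$, and let $\lambda=2^{\mathfrak t}$ and $|H_0|\le\lambda$. If every task has dimension at most $\mathfrak t$, then the $p_\xi$ can be chosen, each at its own stage, so that the chain is free.

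*Proof.* By extending a well-ordered basis at each stage, we regard all the $H_\xi$ as subspaces of $W$. At stage $\xi$, let $\mathcal B$ be the set of branches obtained in (c) at earlier stages. Its size is at most $|\xi|\cdot\kappa<\lambda$. Apply Lemma 4.2 to $T_\xi$ and $\mathcal B$ to get $\mathcal F_\xi$. Let $p_\xi$ be any ultrafilter extending $\mathcal F_\xi$.

Let $J$ and $(Z_\xi)$ be as in the definition of freeness, and fix $\xi\in J$. By (1) and (a), a sequence in $T_\xi$ represents a non-zero coset of $H_\xi$ exactly when it is moving for $\mathcal F_\xi$.

Choose $y_j\in T_\xi$ $(j<\dim Z_\xi)$ representing a basis of $Z_\xi$. All members of the finite set

$$y_j+\operatorname{span}\{y_i:i<j\}$$

are moving. Let $s_{\xi,j}$ be a member whose leading function is least in the linear order $\Lambda^\omega/p_\xi$. The $s_{\xi,j}$ again represent a basis of $Z_\xi$.

Their leading functions are pairwise distinct modulo $p_\xi$. Suppose instead that $i<j$ and that $s=s_{\xi,i}$ and $t=s_{\xi,j}$ satisfy $\ell_s=\ell_t$ $p_\xi$-a.e. Apply (2) to $s$, $t$ and $s+t$ with one common finite set $F$. The two largest elements cancel, so $\ell_{s+t}<\ell_t$ $p_\xi$-a.e. This contradicts the choice of $t$.

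It follows that the free P-filters $\ell_{s_{\xi,j}}(\mathcal F_\xi)$ are pairwise incompatible. For equal $\xi$ this is (b), and for different $\xi$ it follows from (c). Lemma 4.1 gives pairwise disjoint sets $E_{\xi,j}$ in these filters.

Choose $c_{\xi,j}\in W$ and $U_{\xi,j}\in\mathcal F_\xi$ so that $n\mapsto\max(s_{\xi,j}(n)+c_{\xi,j})$ maps $U_{\xi,j}$ injectively into $E_{\xi,j}$. The vectors

$$s_{\xi,j}(n)+c_{\xi,j}\qquad(\xi\in J,\ j<\dim Z_\xi,\ n\in U_{\xi,j})$$

have pairwise distinct maxima, so they are independent. Lemma 2.1 removes the constants. Thus the chain is free. ∎

## 5. Proof of Theorem A

If $\alpha\le\mathfrak h$, put $\lambda=2^{\mathfrak c}$ and use Proposition 3.3. Otherwise $\mathfrak t\le\mathfrak h<\alpha\le\mathfrak t^+$, so $\mathfrak t=\mathfrak h$ and $\alpha=\mathfrak t^+$. In that case put $\lambda=2^{\mathfrak t}$ and use Proposition 4.3.

In both cases $\alpha\le\lambda$. Moreover, if $\gamma<\alpha$ and $\mu=\max(\gamma,\omega)$, then tasks of dimension at most $\mu$ are allowed, $\lambda^\mu=\lambda$, and $\operatorname{cf}\lambda>\mu$.

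### Construction

For a Boolean group $K$, let $\Sigma(K)$ be the group of countably supported elements of $K^\alpha$. Let $\iota_i:K\to\Sigma(K)$ be the $i$-th coordinate embedding. Along with the limit chain, we build an increasing continuous chain of subgroups

$$G_\xi\subseteq H_\xi\times\Sigma(H_\xi).$$

Write $\pi_*$ for the projection to the first factor. For $F\subseteq\alpha$, write $\pi_F$ for the projection to the coordinates in $F$ of the second factor.

Let $H_0$ have basis $\{e_n:n<\omega\}\cup\{a_{i,n}:i<\alpha,\ n<\omega\}$. Let $G_0$ be spanned by the elements

$$w_i(n)=(a_{i,n},\iota_i(e_n)).$$

At stage $\xi$, bookkeeping provides a subspace $R_\xi\subseteq G_\xi^\omega$ of some dimension $\gamma<\alpha$. Let $\Gamma_\xi\subseteq\alpha$ be the set of coordinates at which some term of some member of $R_\xi$ is non-zero. Then $|\Gamma_\xi|\le\max(\gamma,\omega)$.

Let $T_\xi$ be spanned by all coordinate sequences of members of $R_\xi$, including the sequences of first components. Its dimension is at most $\max(\gamma,\omega)$. Choose $p_\xi$ by the relevant proposition. Applying $L_\xi$ coordinatewise gives a linear map

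$$\widehat L_\xi:R_\xi\to H_{\xi+1}\times\Sigma(H_{\xi+1}).$$

Put $G_{\xi+1}=G_\xi+\widehat L_\xi(R_\xi)$.

Let $G=G_\lambda$, with the topology inherited from $H\times H^\alpha$. It is Hausdorff by Proposition 2.3.

Every subspace of $G^\omega$ of dimension less than $\alpha$ lies in some $G_\eta^\omega$ with $\eta<\lambda$, and each $G_\eta^\omega$ has at most $\lambda$ such subspaces. So standard bookkeeping makes each of them equal to some $R_\xi$. Every $r\in R_\xi$ has the $p_\xi$-limit $\widehat L_\xi(r)\in G$. Therefore **$G^\gamma$ is countably compact for all $\gamma<\alpha$.**

### No convergent sequences

We show by induction that $\pi_*$ is injective on $G_\xi$. This is clear for $G_0$ and at limit stages.

Suppose $\pi_*(g+\widehat L_\xi(r))=0$, where $g\in G_\xi$ and $r\in R_\xi$. By (1), $\pi_*\circ r$ is constant $p_\xi$-a.e. By the induction hypothesis, so is $r$. Hence $g+\widehat L_\xi(r)$ belongs to $G_\xi$, and therefore equals $0$.

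Thus $G$ maps continuously and injectively into $H$. By Proposition 2.3, $G$ has no non-trivial convergent sequences.

### $G^\alpha$ is not countably compact

We first show that

$$\pi_F(G)\cap H_\xi^F=\pi_F(G_\xi)\qquad(F\subseteq\alpha\text{ finite},\ \xi<\lambda).\tag{3}$$

Suppose $\zeta\ge\xi$, $g\in G_\zeta$, $r\in R_\zeta$, and $\pi_F(g+\widehat L_\zeta(r))\in H_\xi^F$. By (1), each of the finitely many coordinate sequences of $\pi_F\circ r$ is constant $p_\zeta$-a.e. So for some $n$,

$$\pi_F(g+\widehat L_\zeta(r))=\pi_F(g+r(n))\in\pi_F(G_\zeta).$$

Induction on $\zeta$ now gives (3).

Suppose $G^\alpha$ is countably compact. Then there is a free ultrafilter $q$ such that each sequence $w_i$ has a $q$-limit $g_i\in G$. It follows that $h=q\text{-}\lim_n e_n$ exists in $H$, and that the second component of $g_i$ is $\iota_i(h)$.

We have $h\notin H_0$. Otherwise some character of $H_0$ would vanish at $h$ and equal $1$ at all but finitely many $e_n$. Its coherent extension would contradict $h=q\text{-}\lim_n e_n$.

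Take $\xi$ with $h\in H_{\xi+1}\setminus H_\xi$. Choose a linear functional $\chi$ on $H_{\xi+1}$, not necessarily continuous, that vanishes on $H_\xi$ and has $\chi(h)=1$. Put

$$Q=\{(\chi(x_i))_{i<\alpha}:\ (y,x)\in G_{\xi+1}\}\subseteq\mathbb F_2^\alpha.$$

The space $Q$ is a linear image of $R_\xi$. So $\dim Q<\alpha$, and all members of $Q$ vanish outside $\Gamma_\xi$.

On the other hand, (3) gives $\pi_F(g_i)\in\pi_F(G_{\xi+1})$ for every finite $F\subseteq\alpha$ and every $i\in F$. Hence $Q$ projects onto $\mathbb F_2^F$ for every finite $F$.

If $\alpha\le\omega$, this is impossible for $|F|=\dim Q+1$. If $\alpha>\omega$, then $|\Gamma_\xi|<\alpha$, and it is impossible for $F=\{i\}$ with $i\notin\Gamma_\xi$. This proves Theorem A. ∎

## 6. Proof of Theorem B

NCF states that for any free ultrafilters $q,u$ on $\omega$, there is a finite-to-one $f:\omega\to\omega$ with $f(q)=f(u)$. Assume NCF, and let $X$ be a space such that $X^{\mathfrak c}$ is countably compact. We show that all powers of $X$ are countably compact.

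Fix a free ultrafilter $u$. Suppose that for each finite-to-one $f$ there is a sequence $s_f$ in $X$ with no $f(u)$-limit. There are only $\mathfrak c$ such functions $f$. So there is a free ultrafilter $q$ for which every $s_f\circ f$ has a $q$-limit.

Choose a finite-to-one $f$ with $f(q)=f(u)$. A $q$-limit of $s_f\circ f$ is an $f(q)$-limit of $s_f$, a contradiction.

Hence, for some free ultrafilter $p=f(u)$, every sequence in $X$ has a $p$-limit. This property passes to all powers of $X$, so they are all countably compact. In particular, no $\alpha>\mathfrak c$ is realizable. ∎

## 7. Proof of Theorem C

**Lemma 7.1.** Let $B$ be a basis of a vector space, and let $K_0,\dots,K_m$ be subspaces whose sum is direct. There is a partition $B=B_0\sqcup\dots\sqcup B_m$ such that $K_i\cap\operatorname{span}(B\setminus B_i)=0$ for each $i$.

*Proof.* Suppose first that the $K_i$ are finite-dimensional. Write bases of them as the rows of a matrix with columns indexed by $B$. The rows are independent, so some maximal minor is non-zero. Laplace expansion along the $m+1$ groups of rows gives a partition of the columns of this minor into $m+1$ sets such that each corresponding square block is non-singular. Distribute the other columns arbitrarily.

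In general, for each non-zero $y\in K_i$, the condition that the support of $y$ meets $B_i$ defines a clopen subset of the compact space $(m+1)^B$. These sets have the finite intersection property by the first paragraph. ∎

### Proof of part 1

Let $H_0$ have basis $(e_k)_{k<\omega}$. Use Proposition 3.3 to build a free chain of length $2^{\mathfrak c}$ whose tasks run through all subspaces of $H^\omega$ of dimension at most $m$. The bookkeeping is as in Section 5. Then $H$ is Hausdorff, $H$ has no non-trivial convergent sequences, and $H^m$ is countably compact. Also $\dim(H_{\xi+1}/H_\xi)\le m$ for all $\xi$.

**Claim.** If $(x_n^i)_{i\le m,\,n<\omega}$ is independent in $H$, then the sequence $x_n=(x_n^0,\dots,x_n^m)$ has no $q$-limit in $H^{m+1}$ for any free ultrafilter $q$.

*Proof.* Suppose it has one. By Lemma 2.1, after translating and deleting finitely many terms, we may assume the limit is $0$.

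Apply Lemma 2.2 to the set of all $x_n^i$. This gives $C$, $J$ and sequences $b_{\xi,j}$ with $j<d_\xi\le m$. Choose $U_\xi\in p_\xi$ so that all the vectors $b_{\xi,j}(n)$ with $n\in U_\xi$ are independent, and extend them to a basis $B$ of $C$. Put

$$K_i=\operatorname{span}\{x_n^i:n<\omega\},\qquad\Delta=\operatorname{span}\{x_n:n<\omega\}\subseteq C^{m+1}.$$

The $i$-th projection maps $\Delta$ isomorphically onto $K_i$. Partition $B$ by Lemma 7.1.

Fix $\xi\in J$. Shrink $U_\xi$ within $p_\xi$ so that, for each $j$, the vectors $b_{\xi,j}(n)$ with $n\in U_\xi$ all lie in a single piece of the partition. There are at most $m$ values of $j$, so some piece $B_i$ is missed.

Let $N_\xi$ be the span of these vectors. Then $K_i\cap N_\xi=0$, and hence $\Delta\cap N_\xi^{m+1}=0$. Writing $\iota_k:C\to C^{m+1}$ for the coordinate embeddings, we conclude that the family

$$\iota_k(b_{\xi,j}(n))+\Delta\qquad(k\le m,\ j<d_\xi,\ n\in U_\xi)$$

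is independent in $C^{m+1}/\Delta$.

Now apply $(*)$ **in this quotient space**. After shrinking each $U_\xi$ once more within $p_\xi$, the union of these families over $\xi\in J$ is independent. Therefore

$$N=\operatorname{span}\{b_{\xi,j}(n):\xi\in J,\ j<d_\xi,\ n\in U_\xi\}$$

satisfies $\Delta\cap N^{m+1}=0$.

So there is a character $\psi$ of $C^{m+1}$ that vanishes on $N^{m+1}$ and equals $1$ at every $x_n$. Each $\psi\circ\iota_k$ vanishes on $N$, so it extends to a coherent character by Lemma 2.2. Thus $\psi$ extends to a continuous character of $H^{m+1}$. This contradicts $q\text{-}\lim_n x_n=0$. ∎

Let $\varphi_k$ be the coherent extension of the $k$-th coordinate functional of $H_0$. The set

$$O_k=\{x\in H:\ \varphi_k(x)=1\text{ and }\varphi_l(x)=0\text{ for all }l<k\}$$

is open and contains $e_k$. Any choice of points $y_k\in O_k$ is independent: given a non-empty finite sum, apply $\varphi_k$ for the least index $k$ that occurs.

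By the Claim, the open sets $\prod_{i\le m}O_{(m+1)n+i}$ $(n<\omega)$ witness that $H^{m+1}$ is not selectively pseudocompact. Take $G=H$. ∎

### Proof of part 2

Let $G$ be a topological group, written multiplicatively, all of whose finite powers are selectively pseudocompact. Countably many basic open sets in a power involve only countably many coordinates, so it suffices to treat $G^\omega$ (see also [18, Lemma 1.9]). Let $U_n=\prod_{i<\omega}U_{n,i}$ be non-empty basic open sets.

The group $G$ is pseudocompact. By Comfort and Ross [6], it is a subgroup of a compact group $\overline G$ and meets every non-empty $G_\delta$ subset of $\overline G$. A compact group is the inverse limit of its metrizable quotients, and these form a countably directed system. So there are a compact metric group $K$, a continuous surjective homomorphism $\overline\pi:\overline G\to K$, and non-empty open sets $O_{n,i}\subseteq K$ of diameter at most $2^{-n}$, such that $\pi=\overline\pi|_G$ satisfies

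$$\pi^{-1}(O_{n,i})\subseteq U_{n,i}\qquad(n,i<\omega).$$

The fibres of $\overline\pi$ are non-empty $G_\delta$ sets, so $\pi(G)=K$.

By sequential compactness of $K^\omega$, there are an infinite $A\subseteq\omega$ and points $y_i\in K$ such that, for each $i$, the sets $O_{n,i}$ converge to $y_i$ along $A$. Choose $w_i\in\pi^{-1}(y_i)$, and partition $A$ into infinite sets $A_k$ $(k\ge1)$.

Since $G^k$ is selectively pseudocompact, there are points $x_{n,i}\in\pi^{-1}(O_{n,i})$, for $n\in A_k$ and $i<k$, such that $(x_{n,i})_{i<k}$ has a limit $(z_{k,i})_{i<k}$ along some free ultrafilter on $A_k$. Necessarily $\pi(z_{k,i})=y_i$.

Replace $x_{n,i}$ by $x_{n,i}z_{k,i}^{-1}w_i$. Its image under $\pi$ is unchanged, and the limit becomes $(w_i)_{i<k}$. Choose all remaining $x_{n,i}\in U_{n,i}$ arbitrarily.

Then $x_n=(x_{n,i})_{i<\omega}$ belongs to $U_n$. A basic neighbourhood of $w=(w_i)_{i<\omega}$ depends only on the first $k$ coordinates for some $k\ge1$, so it contains $x_n$ for infinitely many $n\in A_k$. Hence $w$ is a $p$-limit of $(x_n)$ for some free ultrafilter $p$. ∎
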